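\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbf R}
\newcommand{\p}{\boldsymbol p}
\newcommand{\Lb}{\mathscr L}
\newcommand{\Hh}{\mathcal H^1}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}

\title[Crossings and junctions]{Allen--Cahn interfaces with boundary:\\ crossings and junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Badran, del Pino and Guaraco proved that every finite family of pairwise disjoint segments in the plane is a limit of nodal sets of Allen--Cahn sections of a line bundle. We remove the disjointness assumption. Call a finite union of segments \emph{interlaced} if, at each of its points, the numbers of edges on the two sides of any line differ by at most one. This allows crossings of every order, T-junctions, and junctions of every odd valence. We prove that each interlaced network is a limit interface, with fixed punctures, for a general even double-well potential.

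The condition is sharp: a network is a limit interface for all such potentials if and only if it is interlaced. The proof uses no gluing. We compute the Leray--Schauder index of the solutions near a network by deforming the potential to the sine-Gordon potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of the Allen--Cahn equation
\begin{equation}\label{eq:AC}
 \eps^2\Delta u-W'(u)=0
\end{equation}
with bounded energy concentrate, as $\eps\to0$, on generalised minimal hypersurfaces \cite{HT}. The converse problem is to decide which minimal objects arise in this way. Pacard and Ritor\'e \cite{PR} treated closed, separating, nondegenerate hypersurfaces. To allow a prescribed boundary, Fr\"ohlich and Struwe \cite{FS} replaced functions by sections of a real line bundle, and Guaraco and Lynch \cite{GL} developed the compactness theory in that setting. In the plane, Badran, del Pino and Guaraco \cite[Theorem D]{BPG} then showed that every finite union of \emph{pairwise disjoint} segments is a limit of nodal sets.

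Stationary configurations in the plane may also have crossings and junctions. In this paper we determine which of them, with multiplicity one, are limit interfaces independently of the choice of $W$.

\subsection{The line bundle framework}
A potential $W\in C^\infty(\R)$ is \emph{admissible} if it is even and
\[
 W(1)=W'(1)=0,\qquad W''(1)>0,\qquad W'<0\ \text{ on }(0,1).
\]
This includes the potentials of \cite{BPG}. The further monotonicity condition imposed there is not needed. Multiplying $W$ by a constant only rescales $\eps$, so we assume $\int_{-1}^1\sqrt{2W}=1$. Two examples are the standard potential, a multiple of $(1-u^2)^2$, and the sine-Gordon potential $W_{\rm sG}=\frac{\pi^2}{32}\cos^2(\pi u/2)$.

Let $\p\subset\R^2$ be a finite set with an even number of points, called punctures. Let $\Lb_{\p}$ be the flat real line bundle over $\R^2\setminus\p$ with holonomy $-1$ around each puncture. A \emph{solution on $\Lb_{\p}$} is a section $u$ with $|u|\le1$ which satisfies \eqref{eq:AC} in local trivialisations and whose energy measure
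\[
 \mu_u=e\,dz,\qquad e=\tfrac\eps2|\nabla u|^2+\tfrac1\eps W(u),
\]
is finite. The bundle is trivial near infinity, and we choose the sign of $u$ so that $u\to1$ there. A \emph{limit interface} is a weak limit of energy measures of solutions with $\eps\to0$.

\subsection{Interlaced networks}
A \emph{weighted network} is a locally finite sum of length measures of segments. Near each point of its support it is a cone, with distinct unit directions $\tau_i$ and integer multiplicities $m_i$. The \emph{valence} of the point is $\sum m_i$. The point is a \emph{vertex} unless the cone is a multiple of a line, and it is \emph{balanced} if $\sum m_i\tau_i=0$. We call the weighted network \emph{interlaced} if, at every point,
\begin{equation}\label{eq:interlace}
 \Big|\sum_i m_i\sgn(\tau_i\cdot\nu)\Big|\le1\qquad\text{for all }\nu\in S^1.
\end{equation}
A \emph{network} is a finite union $\Gamma$ of compact segments, identified with the measure $\Hh|_\Gamma$. Its \emph{boundary} $\partial\Gamma$ is its set of points of odd valence.

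Let $v$ be a vertex of a network, of valence $n_v$. If $n_v$ is even, \eqref{eq:interlace} says that the directions come in opposite pairs, and we put $k_v=0$. If $n_v$ is odd, discard the opposite pairs and let $2k_v+1$ be the number of remaining directions. Then \eqref{eq:interlace} says that these alternate with their opposites on the circle. Three directions are interlaced exactly when no open half-plane contains them all.

\begin{mainthm}\label{thm:A}
Let $W$ be admissible, let $\Gamma$ be an interlaced network, and let $\p=\partial\Gamma$. For all sufficiently small $\eps>0$ there is a solution $u_\eps$ on $\Lb_{\p}$ such that, as $\eps\to0$,
\[
 \mu_{u_\eps}\rightharpoonup\Hh|_\Gamma\qquad\text{and}\qquad \{u_\eps=0\}\to\Gamma\ \text{ in the Hausdorff distance.}
\]
\end{mainthm}

In particular, \cite[Theorem D]{BPG} holds for any $N$ segments with $2N$ distinct endpoints such that two of them never share more than one point. Any number of them may pass through the same point, at any angles, and that point may be the endpoint of another segment. No genericity or nondegeneracy is assumed.

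\subsection{Sharpness}
Stationarity imposes no condition on the angles at a puncture. Nevertheless, \eqref{eq:interlace} cannot be weakened in Theorem~\ref{thm:A}.

\begin{mainthm}\label{thm:B}
\leavevmode
\begin{enumerate}
\item Every limit interface for $W_{\rm sG}$ is interlaced. Hence a network is a limit interface for every admissible potential if and only if it is interlaced.
\item If no three punctures are collinear, the limit interfaces for $W_{\rm sG}$ are exactly the interlaced networks with boundary $\p$.
\item For the standard potential, a network with all valences at most four is a limit interface if and only if it is interlaced.
\end{enumerate}
\end{mainthm}

Away from the punctures, and for solutions of bounded Morse index, the first assertion is due to Chodosh and Mantoulidis \cite{CM}. They rely on the inverse scattering analysis of Liu and Wei \cite{LW}. We need it at the punctures and without index bounds, and we derive it directly from the classical Lax pair.

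\subsection{The degree of a network}
Solutions are the fixed points of a compact map (Section~\ref{sec:index}), so an open and closed set of solutions has a Leray--Schauder index. Let $d$ be the bounded Lipschitz distance between finite measures. Theorem~\ref{thm:A} follows from an exact count.

\begin{mainthm}\label{thm:C}
Let $W$ be admissible, let $\Gamma$ be a network, and let $\p=\partial\Gamma$. For all small $\delta>0$ outside a countable set, and all $\eps<\eps_0(\delta)$, the solutions with $d(\mu_u,\Gamma)<\delta$ form an open and closed subset of the set of solutions. Its index is
\begin{equation}\label{eq:degree}
 \prod_{v\text{ vertex of }\Gamma}(-1)^{\binom{\lceil n_v/2\rceil}{2}}\,2^{k_v}
\end{equation}
if $\Gamma$ is interlaced, and $0$ otherwise.
\end{mainthm}

At a crossing of $l$ lines, the sign agrees with the Morse index $l(l-1)/2$ of the $2l$-ended sine-Gordon solutions \cite{LW}.

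\subsection{Key ideas and organisation of the paper}
The construction in \cite{BPG} glues nondegenerate local models. So does the construction of entire solutions along generic line arrangements in \cite{KLPW}. For a general potential, such models are not available at most of the vertices allowed in Theorem~\ref{thm:A}. We use three homotopies instead.

The first deforms $W$ to $W_{\rm sG}$. In Section~\ref{sec:limits} we show that only countably many limit interfaces occur along this deformation, so solutions cannot drift away from $\Gamma$. For $W_{\rm sG}$, all limits are sums of segments joining punctures (Section~\ref{sec:necessity}). The second homotopy pins the solution along a wall which separates the vertices, and gives a product formula for the index. The third moves the punctures. It gives a recursion for the factors, which we solve in Section~\ref{sec:existence} using that the total index is one. The two longest proofs are postponed to Section~\ref{sec:technical}.

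\subsection{Further questions}
Our method gives no rate of convergence, whereas \cite{BPG} obtains fine asymptotics for disjoint segments. We do not treat limits of higher multiplicity beyond Theorem~\ref{thm:B}. Nor do we describe the non-interlaced limits which an individual potential other than $W_{\rm sG}$ may have. By Theorem~\ref{thm:C}, such networks have index zero.

\subsection{Notation}
Points are written $z=(x,y)$. We fix an admissible $W$ and let $W_s$, $s\in[0,1]$, be the normalised multiple of $(1-s)W+sW_{\rm sG}$. All constants are uniform in $s$, and we usually drop the subscript. The increasing heteroclinic with $H(0)=0$ is denoted by $H$, so that $\int H'^2=1$. We fix $b\in(0,1)$ and $\kappa>0$ with $W_s''\ge\kappa$ near $[b,1]$, and put $Z=\{|u|\le b\}\cup\p$. For a sequence $u_j$ we write $\mu_j$, $Z_j$ and so on, and we pass to subsequences without comment.

\section{Preliminaries}

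\subsection{Basic estimates}
Let $|u|\le1$ solve \eqref{eq:AC} over $\Omega\setminus\p$. The Harnack inequality and gradient estimates for $1\pm u$ give
\begin{equation}\label{eq:grad}
 \eps|\nabla u|\le C(1-|u|),\qquad e\le CW(u)/\eps\qquad\text{where }\dist(\cdot,\p\cup\partial\Omega)\ge\eps.
\end{equation}
Near a puncture $p$, the lift $\mathbf u(\zeta)=u(p+\eps\zeta^2)$ is odd and solves $\Delta\mathbf u=4|\zeta|^2W'(\mathbf u)$. It extends smoothly across $0$, so
\begin{equation}\label{eq:puncture}
 |\nabla u|\le C(\eps|z-p|)^{-1/2}\qquad\text{in }\overline{B_\eps(p)}.
\end{equation}
Outside $Z$ we have $\eps^2\Delta(1-|u|)\ge\kappa(1-|u|)$, and hence
\begin{equation}\label{eq:decay}
 1-|u|\le C\exp\big(-c\dist(\cdot,Z\cup\partial\Omega)/\eps\big).
\end{equation}

For $R\ge2$ and $r=|z-z_0|>0$, put
\begin{equation}\label{eq:barrier}
 v_{z_0,R}=H\big((r-R)/\eps\big)-\eps^2\exp(-r).
\end{equation}
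For small $\eps$, this is a strict subsolution of \eqref{eq:AC}. Indeed,
\[
 \eps^2\Delta v-W'(v)\ge\eps H'/r-\eps^4\exp(-r)+W'(H)-W'\big(H-\eps^2\exp(-r)\big).
\]
Where $|H|\ge b$ the last difference is at least $\kappa\eps^2\exp(-r)$, and elsewhere the first term dominates.

Fix $R$ with $\p\subset B_{R-2}$. A solution on $\Lb_{\p}$ tends to $1$ at infinity at the rate \eqref{eq:decay}. Sliding $v_{0,R'}$ from large $R'$ down to $R'=R$ therefore gives
\begin{equation}\label{eq:outer}
 u\ge v_{0,R}\qquad\text{on }\{|z|\ge R-1\}.
\end{equation}

\subsection{The stress tensor and its potential}
The tensor $T=eI-\eps\nabla u\otimes\nabla u$ is divergence free and has trace $2W(u)/\eps$. Put $\xi=\frac\eps2|\nabla u|^2-W(u)/\eps$. On a disc without punctures there is thus a function $\Phi$ whose Hessian is the cofactor matrix of $T$:
\begin{equation}\label{eq:Airy}
 \nabla^2\Phi=\eps\nabla u\otimes\nabla u-\xi I,\qquad \Delta\Phi=2W(u)/\eps .
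\end{equation}
This function was used for entire solutions by Smyrnelis \cite{Sm} and Wang \cite{Wa}. It is semiconvex by the following local form of Modica's inequality \cite{Mo}; compare \cite{HT}.

\begin{lemma}\label{lem:modica}
If $|u|\le1$ is a scalar solution in $B_r(z)$ and $r\ge2\eps$, then $\xi(z)\le C/r$.
\end{lemma}

\begin{proof}
Take $\eps=1$ and $z=0$. Let $z_0$ maximise $(r-1-|z|)\xi$ on $\overline{B_{r-1}}$, and put $m=\xi(z_0)$ and $\rho=r-1-|z_0|$. It suffices to bound $m\rho$. Since $m\le C$ by \eqref{eq:grad}, we may assume $m>0$ and $\rho\ge1$. On $B_{\rho/2}(z_0)$ we have $\xi\le2m$.

Let $F=W+\frac m4(2-u^2)$ and $P=\frac12|\nabla u|^2-F(u)$. Then $P-8m|z-z_0|^2/\rho^2$ has a positive interior maximum in that ball. At the maximum point, $|\nabla P|+(\Delta P)^+\le Cm/\rho$, $|\nabla u|^2\ge2F\ge m/2$, and $|F'|\le C\sqrt F\le C|\nabla u|$. Using $\nabla^2u\,\nabla u=\nabla P+F'\nabla u$, we obtain
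\[
 \Delta P=|\nabla^2u|^2+\tfrac m2|\nabla u|^2-F'W'\ge F'(F'-W')-C|\nabla P|+\tfrac14m^2.
\]
The first term on the right is nonnegative because $uW'(u)\le0$. Hence $m\rho\le C$.
\end{proof}

We also use a well-known elementary fact.

\begin{lemma}\label{lem:odd}
The sum of an odd number $n\ge3$ of unit vectors in an open half-plane has length greater than one.
\end{lemma}

\begin{proof}
Order the vectors by angle and project onto the middle one. Pair each vector on one side of it with a vector on the other side. A pair contributes $\cos\alpha+\cos\beta>0$, since $\alpha,\beta\ge0$ and $\alpha+\beta<\pi$.
\end{proof}

\section{Limit interfaces}\label{sec:limits}

In this section $u_j$ solves \eqref{eq:AC} with $\eps_j\to0$ and potential $W_{s_j}$, where $s_j$ converges.

\subsection{The interior theory}
The next result is essentially the planar case of \cite{HT}. We give a proof because our potentials vary and because we need part (iii). We use the theorem of Allard and Almgren \cite[\S3]{AA}: a stationary $1$-varifold with density bounded below on its support is, near almost every point, a segment with constant density; if it is integral, it is a weighted network.

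\begin{proposition}\label{prop:local}
Let $|u_j|\le1$ be scalar solutions on a disc, with locally bounded energy. Along a subsequence the following hold.
\begin{enumerate}
\item[(i)] The measures $\mu_j$ converge to a weighted network $\mu$, all of whose points are balanced. Up to affine functions, $\Phi_j$ converges locally uniformly to a convex, piecewise affine function $\Phi$ with $\Delta\Phi=\mu$.
\item[(ii)] $Z_j\to\spt\mu$ locally in the Hausdorff sense.
\item[(iii)] Suppose that near $[-2a,2a]^2$ the measure $\mu$ is the $x$-axis with multiplicity $m$. There are slices $\{x_j\}\times[-a,a]$, with $|x_j|<a$, and $m$ points on each, at mutual distances $\gg\eps_j$, with the following property. The $\eps_j$-rescalings of $u_j$ about these points converge in $C^1_{\rm loc}$ to $\pm H(y)$. About points of the slice at distance $\gg\eps_j$ from them, the only limits are $\pm1$.
\end{enumerate}
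In particular, the limiting phase changes sign across an edge exactly when its multiplicity is odd.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:modica}, $\Phi_j+C|z|^2$ is convex on each smaller disc, and its Laplacian is bounded in $L^1$. After subtracting affine functions, the $\Phi_j$ are therefore locally equi-Lipschitz and converge to some $\Phi$. Let $\mu$ and $\Sigma$ be the limits of $\mu_j$ and $Z_j$. The function $n(r)=\int_{B_r(z)}\Delta\Phi_j$ satisfies
\[
 n(r)=r\int_{\partial B_r(z)}(\Delta\Phi_j-\partial_{rr}\Phi_j)\le rn'(r)+Cr^2 .
\]
If $z\in Z_j$, then $n(\eps_j)\ge c\eps_j$, and so $n(r)\ge cr-Cr^2$ for $r\ge\eps_j$. Thus $\Delta\Phi$ has density bounded below on $\Sigma$, and $\Sigma$ has locally finite length. Off $\Sigma$, $e_j\to0$ locally uniformly by \eqref{eq:grad} and \eqref{eq:decay}. This proves (ii). It also gives $\xi_j^+\to0$ in $L^1_{\rm loc}$, by dominated convergence, so $\Phi$ is convex.

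The derivative of the $BV$ map $\nabla\Phi$ is carried by a set of locally finite length, so it equals its jump part \cite[\S3.9]{AFP}. Being symmetric and nonnegative, it has the form $\theta\,\nu\otimes\nu\,\Hh$ on a rectifiable set with normal $\nu$. Its cofactor matrix is divergence free, so this set with density $\theta$ is a stationary varifold. By \cite{AA}, near $\Delta\Phi$-almost every point it is a segment with constant density.

Suppose that near $[-2a,2a]^2$ it is the $x$-axis. Then $\partial_{xx}\Phi_j=\eps_j(\partial_xu_j)^2-\xi_j\rightharpoonup0$ there, so
\[
 q_j:=\eps_j(\partial_xu_j)^2+|\xi_j|\to0\qquad\text{in }L^1([-2a,2a]^2).
\]
Since $|\xi_j|\le e_j\le C\Delta\Phi_j$, it follows that $\xi_j\to0$ in $L^1_{\rm loc}$ on the whole disc. Hence $\mu=\Delta\Phi$.

The weak maximal inequality in the variable $x$ gives $|x_j|<a$ such that, integrating within the square,
\begin{equation}\label{eq:slab}
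 \int_{|x-x_j|<r}e_j\le Cr,\qquad \int_{|x-x_j|<r}q_j\le o(1)\,r\qquad\text{for all }r\le a .
\end{equation}
Every blow-up centred on the slice is then independent of $x$ and has $\xi=0$. So it is $\pm1$ or a translate of $\pm H(y)$. By the first bound with $r=\eps_j$, only boundedly many heteroclinics occur, say $m$.

Now $\int_{-a}^a\partial_{yy}\Phi_j(x_j,y)\,dy\to\theta$, and each heteroclinic contributes $1$ to this limit. The rest of the slice contributes nothing. Indeed, by \eqref{eq:slab}, the part of $Z_j$ within $k\eps_j$ of the slice is covered by $Ck$ discs of radius $\eps_j$. So the points of the slice within $k\eps_j$ of $Z_j$ have total length at most $Ck^2\eps_j$. By \eqref{eq:grad} and \eqref{eq:decay}, the points at distance at least $k_0\eps_j$ from $Z_j$ contribute at most $C\sum_{k\ge k_0}k^2\exp(-ck)+o(1)$.

Thus $\theta=m$. The varifold is integral, and (i) and (iii) follow.
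\end{proof}

\subsection{Behaviour at the punctures}
The following is a planar refinement of the compactness theorem in \cite{GL}.

\begin{proposition}\label{prop:global}
Let $u_j$ be solutions on $\Lb_{\p_j}$, where $\p_j\to\p$ without collisions. Their energies are bounded. Along a subsequence, $d(\mu_j,\mu)\to0$ and $Z_j\to\spt\mu$, where $\mu$ is a finite weighted network. It is balanced off $\p$, and its points of odd valence are exactly the punctures.
\end{proposition}

\begin{proof}
Integrate $\operatorname{div}(Tz)=2W/\eps$ outside the discs $B_\eps(p)$. The boundary terms are bounded by \eqref{eq:puncture}, so \eqref{eq:grad} and \eqref{eq:puncture} bound the energy. No energy escapes to infinity, by \eqref{eq:outer} and \eqref{eq:decay}.

Next, test $\operatorname{div}T=0$ with $(z-p)\chi(|z-p|/r)$, where $\chi$ is a cut-off equal to $1$ on $[0,1]$ and supported in $[0,2)$. By \eqref{eq:puncture} there is no boundary term at $p$. We get
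\begin{equation}\label{eq:noatom}
 \mu_j(B_r(p))\le C\mu_j\big(B_{2r}(p)\setminus B_r(p)\big)+C\eps_j,\qquad p\in\p_j .
\end{equation}
Letting $j\to\infty$ and then $r\to0$ shows that $\mu$ has no atoms at $\p$.

Proposition~\ref{prop:local} applies off $\p$. Near $p\in\p$, a cut-off argument shows that the first variation of $\mu$ vanishes on vector fields vanishing at $p$. So it is a point force at $p$. Adding to $\mu$ its reflection through $p$ cancels this force, and \cite{AA} shows that $\mu$ has finitely many edges near $p$. The parity of the valences follows by counting sign changes along small circles.
\end{proof}

\subsection{Countability of the set of limits}
The balancing condition alone allows continuous families of networks with fixed ends. For example, a regular hexagon with six radial legs can be shrunk. The next lemma, proved in Section~\ref{sec:angle}, rules out such families of limit interfaces.

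\begin{lemma}\label{lem:angle}
At a vertex of a limit $\mu$ as in Proposition~\ref{prop:local}, every open half-plane omits at least two of the directions $\tau_i$.
\end{lemma}

\begin{proposition}\label{prop:countable}
Fix $\p$. The set $\mathcal M$ of all limits of $\mu_j$, for solutions $u_j$ on $\Lb_{\p}$ with $\eps_j\to0$ and arbitrary $s_j\in[0,1]$, is countable.
\end{proposition}

\begin{proof}
Each $\mu\in\mathcal M$ defines a finite graph with integer weights, in which the punctures are labelled vertices. There are countably many such graphs. We show that two limits $\mu,\mu'$ with the same graph coincide.

Let $v\mapsto v'$ and $E\mapsto E'$ be the correspondences of vertices and of edges, the edges being viewed as vectors. The displacement $v'-v$ vanishes at the punctures, and all other vertices of $\mu$ are balanced. Hence
\[
 \sum_Em_E|E|=\sum_Em_E\frac{E}{|E|}\cdot E'\le\sum_Em_E|E'| .
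\]
By symmetry equality holds, so each $E'$ is parallel to $E$.

Suppose that some vertices move, and let $v$ be an extreme point of their convex hull. It is not a puncture. Choose an open half-plane which has $v$ on its boundary, contains the other moving vertices, and whose boundary is not parallel to $v'-v$. An edge from $v$ to a fixed vertex is parallel to $v'-v$. So at most one direction at $v$ lies outside the half-plane, contradicting Lemma~\ref{lem:angle}.
\end{proof}

\section{Necessity of the interlacing condition}\label{sec:necessity}

\subsection{The sine-Gordon potential}

\begin{proposition}\label{prop:sG}
For $W_{\rm sG}$, the limits in Propositions~\ref{prop:local} and~\ref{prop:global} are interlaced. At points other than punctures, opposite directions have equal multiplicities.
\end{proposition}

\begin{proof}
Put $\phi=\pi u/2$ and measure lengths in units of $8\eps/\pi^2$. Then $\Delta\phi=-\sin\phi\cos\phi$. Cross-differentiation shows that this is the compatibility condition of the system
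\begin{equation}\label{eq:lax}
 \vartheta_x=\phi_y\cos\vartheta-\sin\phi\sin\vartheta,\qquad \vartheta_y=-\phi_x\cos\vartheta-\cos\phi ,
\end{equation}
which is the Lax pair written for an angle. Solving \eqref{eq:lax} along a path defines a \emph{transport map}. It is an increasing homeomorphism of $\R$, it commutes with translation by $2\pi$, and it depends only on the homotopy class of the path. The system is invariant under $(\phi,\vartheta)\mapsto(-\phi,\vartheta+\pi)$.

Place the point under study at the origin, and take $\nu=(1,0)$. We may assume that no $\tau_i$ is horizontal or vertical, since the sum in \eqref{eq:interlace} is the mean of its one-sided limits in $\nu$. Let $\gamma_+$ and $\gamma_-$ be paths from $(-r,0)$ to $(r,0)$ passing above and below the origin, where $r$ is small and fixed in the original scale. We choose them piecewise linear, with unit speed and $\dot x\ge c>0$. We also arrange that they cross each ray once, along a slice given by Proposition~\ref{prop:local}(iii), and otherwise stay away from $\spt\mu$.

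Start with the representative $\phi\approx\pi/2$ and with $\vartheta=0$. Continue both along $\gamma_\pm$, and let $\vartheta_\pm$ be the final values.

\emph{Step 1: $|\vartheta_+-\vartheta_-|<\pi$.} If there is no puncture at the origin, then $\vartheta_+=\vartheta_-$. Otherwise, by \eqref{eq:puncture}, both paths can be deformed to a single path through the puncture. They reach it with the same value $\beta$, and leave it with opposite representatives $\pm\phi$. If $Q$ is the transport map for $\phi$ on the second half of the path, then $\vartheta_+=Q(\beta)$ and $\vartheta_-=Q(\beta+\pi)-\pi$. The inequality follows from $0<Q(\beta+\pi)-Q(\beta)<2\pi$.

\emph{Step 2: computation of $\vartheta_\pm$.} In a pure phase $\phi=\pm\pi/2$, the equation along the path is $\dot\vartheta=\mp\dot x\sin\vartheta$. Its attracting equilibria are given by $\cos\vartheta=\pm1$. For a heteroclinic $\sin\phi=\tanh(n\cdot z)$, with $|n|=1$ and $n_2\ne0$, substitution shows that
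\[
 \vartheta=2\arctan\Big(\frac{1+n_1}{n_2}\exp(-n\cdot z)\Big)
\]
solves \eqref{eq:lax}. This solution joins attracting equilibria of the two phases. It decreases by $\pi$ when the layer is crossed from below to above.

Patch together these solutions, shifted by multiples of $2\pi$, and the constant equilibria. By Proposition~\ref{prop:local}, the result solves the equation along $\gamma_\pm$ up to an error which is uniformly $o(1)$. The coefficient of the linearised equation is bounded, and it is at most $-c/2$ outside a set of bounded length. By Gronwall's inequality, the true solution stays within $o(1)$ of the patched one.

A ray with $\tau_i\cdot\nu>0$ is crossed downwards by $\gamma_+$ or upwards by $\gamma_-$. The reverse holds if $\tau_i\cdot\nu<0$. Therefore
\[
 \vartheta_+-\vartheta_-=\pi\sum_im_i\sgn(\tau_i\cdot\nu)+o(1),
\]
and Step 1 gives \eqref{eq:interlace}. Away from the punctures the sum vanishes for all $\nu$. As $\nu$ rotates, the sum jumps by twice the difference of the multiplicities of two opposite directions. This gives the last assertion.
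\end{proof}

Together with the energy bound, this shows that every limit interface for $W_{\rm sG}$ has the form
\begin{equation}\label{eq:finite}
 \mu=\sum_{\{p,q\}\subset\p}n_{pq}\,\Hh|_{[p,q]},\qquad n_{pq}\in\{0,1,\dots,C\},
\end{equation}
with $C$ locally uniform in $\p$. In particular, there are finitely many of them.

\subsection{The standard potential}
The next result is needed only for Theorem~\ref{thm:B}(3). It uses the model solution $U$ of \cite[Theorem A and \S3]{BPG}. This is the unique bounded solution, up to sign, with $\eps=1$, one puncture at $0$, and nodal set the positive $x$-axis. It converges exponentially, with its derivatives, to $H(y)$ along that axis and to a pure phase away from it.

\begin{proposition}\label{prop:quartic}
For the standard potential, every limit interface satisfies $|\sum m_i\tau_i|\le1$ at each puncture.
\end{proposition}

\begin{proof}
The flux $F=\int_{\partial B_r(p)}T\nu$ does not depend on small $r$, and along the sequence it converges to $\sum m_i\tau_i$. Blowing up at scale $\eps$, it suffices to prove $|F|\le1$ for a solution $|u|\le1$ on the once-punctured plane with $\eps=1$.

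Rotate so that the lift has $\nabla\mathbf u(0)=(0,a)$ with $a\ge0$. Letting $r\to0$ shows that $F=a^2F_0$ for a universal vector $F_0$. For $U$, letting $r\to\infty$ gives $|F|=1$. So we must show that $a\le\partial_2\mathbf U(0)$, where $\mathbf U$ is the lift of $U$ which is positive for $\zeta_2>0$.

Let $w$ and $q$ be the odd and even parts of $\mathbf u$ in $\zeta_2$. With $W'(t)=\lambda(t^3-t)$ we have
\[
 \Delta w=4|\zeta|^2\big(W'(w)+3\lambda q^2w\big).
\]
Thus $w^+$ is a subsolution of the lifted equation in $\{\zeta_2>0\}$, with zero boundary values. It lies below the maximal solution $\mathbf V\le1$ with zero boundary values. This solution satisfies $\mathbf V\ge\mathbf U>0$, and it is even in $\zeta_1$ by maximality. By uniqueness, its odd extension is $\mathbf U$. Hence $w\le\mathbf U$ for $\zeta_2>0$, which gives the bound on $a$.
\end{proof}

\section{Existence of sections modelling an interlaced network}\label{sec:existence}

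\subsection{The fixed point index}\label{sec:index}
Let $X$ be the Banach space of bounded continuous sections of $\Lb_{\p}$ which tend to zero at the punctures. For $u\in X$, define $\Pi u$ by truncating $u$ to $[-1,1]$ and then, on $\{|z|\ge R-1\}$, taking the maximum with $v_{0,R}$. This is continuous, since $v_{0,R}<-1$ on $\partial B_{R-1}$ for small $\eps$.

Fix $M$ so large that $G(t)=t-W_s'(t)/M$ is increasing on $[-2,2]$ for all $s$. Let $K(u)$ be the section $w$ which minimises
\begin{equation}\label{eq:K}
 \int\eps^2|\nabla w|^2+M|w-G(\Pi u)|^2 .
\end{equation}
The comparison principle gives $|w|\le1$, and $w\ge v_{0,R}$ on $\{|z|\ge R-1\}$. So $\Pi w=w$. By elliptic estimates, applied to the lift near the punctures, $K\colon X\to X$ is continuous and has relatively compact image. By \eqref{eq:outer}, its fixed points are exactly the solutions on $\Lb_{\p}$. On the set of fixed points, $u\mapsto\mu_u$ is continuous.

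An open and closed set $A$ of fixed points has a Leray--Schauder index $\ind A$. We use the following properties \cite{GD}. The index is additive, the empty set has index $0$, and the set of all fixed points has index $1$. Along a compact homotopy, the slices of an open and closed set of pairs (parameter, fixed point) have constant index. The index is unchanged by restriction to a closed affine subspace containing the image of the map. Finally, it is multiplicative under Cartesian products. By homotopy invariance, our indices do not depend on $R$ or $M$.

Until Section~\ref{sec:conclusion}, the potential is $W_{\rm sG}$. For a network $\Gamma$ and $\p=\partial\Gamma$, put
\[
 \deg\Gamma=\ind\{u:d(\mu_u,\Gamma)<\delta\}.
\]
Here $\delta$ is so small that no measure \eqref{eq:finite} other than $\Gamma$ lies within $2\delta$ of $\Gamma$. For small $\eps$ this set is open and closed, and two choices of $\delta$ give the same set. A priori $\deg\Gamma$ depends on $\eps$, and all identities below are meant for sufficiently small $\eps$. By Proposition~\ref{prop:sG},
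\begin{equation}\label{eq:zero}
 \deg\Gamma=0\qquad\text{if $\Gamma$ is not interlaced.}
\end{equation}

\subsection{Two rules for the degree}
A \emph{star} is a network formed by segments, its arms, issuing from one point in distinct directions. Its boundary consists of the free ends of the arms, together with the centre if the number of arms is odd. The first rule is proved in Section~\ref{sec:product}.

\begin{proposition}[Product formula]\label{prop:product}
Let $\Gamma$ be an interlaced network. There are stars $S_v$, with the same directions as $\Gamma$ at its vertices $v$, such that $\deg\Gamma=\prod_v\deg S_v$.
\end{proposition}

For the second rule, move each puncture $p$ to a nearby point $p'$. A \emph{descendant} of $\Gamma$ is a network obtained by writing $\Gamma$ as a union of non-overlapping segments $[p,q]$, with $p,q\in\p$, and replacing each of them by $[p',q']$.

\begin{lemma}[Moving the punctures]\label{lem:move}
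If $\Gamma$ is interlaced and $\p'$ is close enough to $\p=\partial\Gamma$, then $\deg\Gamma$ is the sum of the degrees of the distinct descendants of $\Gamma$.
\end{lemma}

\begin{proof}
Move the punctures linearly from $\p$ to $\p'$. Identify the bundles by an isotopy which is a translation near each puncture and the identity outside $B_{R-1}$. This gives a compact homotopy of the maps $K$. During the motion, each measure \eqref{eq:finite} moves by less than $\delta/2$. So none of them is ever at distance $\delta$ from $\Gamma$, and those which end closer than $\delta$ are the descendants. By Proposition~\ref{prop:global}, for small $\eps$ no solution along the homotopy has $d(\mu_u,\Gamma)=\delta$. Homotopy invariance and additivity give the result.
\end{proof}

\subsection{The degree of a star}

\begin{proposition}\label{prop:star}
An interlaced star with $l$ pairs of opposite arms and no other arms has degree $(-1)^{\binom l2}$. If it has $2k+1$ further arms, its degree is $(-1)^{\binom{k+l+1}2}2^k$.
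\end{proposition}

\begin{proof}
\emph{Step 1: segments and simple crossings.} At an extreme point of the convex hull of $\p$, a limit interface has valence one, by \eqref{eq:finite} and \eqref{eq:interlace}. With two punctures, the only possible limit is therefore the segment joining them. Since the total index is one, a segment has degree $1$.

With four punctures at the vertices of a convex quadrilateral, the possible limits are the two pairs of opposite sides and the pair of diagonals. The first two have degree $1$ by Proposition~\ref{prop:product}. Hence the diagonals have degree $-1$. So in the product formula a free end contributes $1$ and a simple crossing contributes $-1$.

\emph{Step 2: an observation.} Consider an interlaced star with an odd number of arms, and a line formed by two opposite arms. One side of the line contains one more arm than the other. Call it the heavy side. Perturb the free ends, keeping the centre fixed, so that the chord joining the ends of these two arms passes on the heavy side.

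A descendant contains either this chord, or the two arms joined to the centre. In the second case, the sum in \eqref{eq:interlace} equals $3$ at the centre when $\nu$ is the normal pointing towards the chord. By \eqref{eq:zero}, only descendants containing the chord can have nonzero degree.

\emph{Step 3: no opposite arms.} We show by induction that for $l=0$ the degree is $\omega_k=(-1)^{k(k+1)/2}2^k$. The case $k=0$ is Step 1. For $k\ge1$, rotate one arm of the star $S$ until it first becomes opposite to another arm. Before that moment the star stays interlaced, and its degree is constant by Lemma~\ref{lem:move}. At that moment we obtain an interlaced star $S_0$ with one pair of opposite arms. Of its other arms, $k$ lie on the heavy side and $k-1$ on the other side.

Apply Lemma~\ref{lem:move} to $S_0$, rotating the same arm slightly in either direction. By Step 2, the backward rotation moves the chord to the light side. The descendants are then a star of degree $\deg S$, and the union of the chord with a star with $2k-1$ arms, which it crosses $k-1$ times. For the forward rotation only the descendant containing the chord counts, and it has $k$ crossings. By Proposition~\ref{prop:product},
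\[
 \deg S+(-1)^{k-1}\omega_{k-1}=\deg S_0=(-1)^k\omega_{k-1}.
\]
Thus $\deg S=2(-1)^k\omega_{k-1}=\omega_k$.

\emph{Step 4: the general case.} Translate the $l$ chords slightly, into general position. If there are no other arms, the centre is not a puncture. The only descendant then has $\binom l2$ simple crossings.

Otherwise, translate each chord towards its heavy side. By Step 2, only the descendant containing all $l$ chords counts. Each chord crosses the other chords and $k+1$ of the unpaired arms. So the degree is
\[
 (-1)^{\binom l2+l(k+1)}\omega_k=(-1)^{\binom{k+l+1}2}2^k.\qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\delta$ as in the definition of $\deg\Gamma$ and outside the set $\{d(\mu,\Gamma):\mu\in\mathcal M\}$, which is countable by Proposition~\ref{prop:countable}. By Proposition~\ref{prop:global}, for small $\eps$ no solution for any $W_s$ has $d(\mu_u,\Gamma)=\delta$. Hence the index of $\{u:d(\mu_u,\Gamma)<\delta\}$ is defined and does not depend on $s$. At $s=1$ it is $\deg\Gamma$. This is computed by \eqref{eq:zero} and Propositions~\ref{prop:product} and~\ref{prop:star}.
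\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The number \eqref{eq:degree} is not zero. So for arbitrarily small $\delta$ and all $\eps<\eps_0(\delta)$, there is a solution with $d(\mu_u,\Gamma)<\delta$. Let $u_\eps$ be a solution minimising $d(\mu_u,\Gamma)$. Then $\mu_{u_\eps}\rightharpoonup\Hh|_\Gamma$. The nodal set lies in $Z$, which converges to $\Gamma$. Conversely, $u_\eps$ changes sign across each edge, so every point of $\Gamma$ is a limit of zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Sufficiency is always given by Theorem~\ref{thm:A}. Necessity in (1) is Proposition~\ref{prop:sG}.

In (2), the segments in \eqref{eq:finite} do not overlap, and no puncture has two opposite directions. At $p$, the sum in \eqref{eq:interlace} therefore jumps by $2n_{pq}$ as $\nu$ passes a normal to $q-p$. Hence $n_{pq}\le1$.

In (3), points of even valence are balanced. Two or four unit vectors with zero sum form opposite pairs. At valence three, Proposition~\ref{prop:quartic} and Lemma~\ref{lem:odd} show that no open half-plane contains all the directions. At valence one there is nothing to prove.
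\end{proof}

\section{Technical proofs}\label{sec:technical}

\subsection{Proof of Lemma~\ref{lem:angle}}\label{sec:angle}
Call a vertex \emph{bad} if the conclusion fails there. Equivalently, the two sectors adjacent to some ray have angles with sum greater than $\pi$. Among the bad vertices of all limits as in Proposition~\ref{prop:local}, choose one of least valence.

After a translation and a dilation, $\mu$ agrees in $B_4$ with a cone $\mathcal C$ having this vertex at the origin. There $\Phi$ is, up to a constant, the support function $\Phi_P$ of a convex polygon $P$. The perimeter of $P$ is the valence. Each sector of $\mathcal C$ has angle less than $\pi$. On the $i$th sector, $\nabla\Phi_P$ is a vertex $a_i$ of $P$. Let $\ell_i$ be the unit bisector of that sector.

\emph{Step 1: choice of scale.} Fix a small $\theta>0$, and let $\mathcal C_\theta$ be the union of the closed sectors of half-angle $\theta$ around the rays. Consider the pairs $(z,r)$, with $|z|\le1$ and $r\ge\eps_j$, such that
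\begin{equation}\label{eq:conical}
 Z_j\cap\big(B_2(z)\setminus B_r(z)\big)\subset z+\mathcal C_\theta .
\end{equation}
Choose such a pair $(z_j,r_j)$ with $r_j$ at most twice the infimum of $r$. Then $r_j\to0$ by Proposition~\ref{prop:local}(ii). Also $z_j\to0$. Indeed, seen from any point $0<|z|\le1$, the initial unit segment of some ray misses $z$ and subtends an angle bounded below, and we take $\theta$ much smaller than this bound.

By semiconvexity, $\dist(\nabla\Phi_j,P)\to0$ uniformly on $B_3$. Integrating $\nabla^2\Phi_j$ along the bisectors, and using \eqref{eq:conical} and \eqref{eq:decay}, we get
\begin{equation}\label{eq:bisector}
 |\nabla\Phi_j(z_j+t\ell_i)-a_i|\le o(1)+C\exp(-ct/\eps_j),\qquad 2r_j\le t\le1 .
\end{equation}
Let $\rho_j\to0$ with $\rho_j\ge r_j$. The functions $\rho_j^{-1}\big(\Phi_j(z_j+\rho_j\,\cdot)-\Phi_j(z_j)\big)$ are equi-Lipschitz, so the rescaled solutions have locally bounded energy by \eqref{eq:grad} and \eqref{eq:Airy}. Any limit $\Psi$ of these functions is convex on $\R^2$, with gradient in $P$. By \eqref{eq:bisector}, each $a_i$ is a limit of subgradients of $\Psi$. Hence
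\begin{equation}\label{eq:recession}
 t^{-1}\Psi(t\,\cdot)\to\Phi_P\qquad\text{as }t\to\infty .
\end{equation}
If $\rho_j/r_j\to\infty$, then \eqref{eq:bisector} shows that every $a_i$ is a subgradient at $0$, so $\Psi=\Phi_P$. Arguing by contradiction with Proposition~\ref{prop:local}(ii), we deduce that for some $L$ and all large $j$,
\begin{equation}\label{eq:neck}
 Z_j\cap\big(B_3(z_j)\setminus B_{Lr_j}(z_j)\big)\subset z_j+\mathcal C_{\theta/2}.
\end{equation}

From now on $\rho_j=r_j$. When studying a ray of multiplicity $m$, we take it to be the positive $x$-axis. We also subtract a linear function so that the adjacent vertices of $P$ are $(0,\pm m/2)$. Then $P$ lies in the left half-plane, so $\Psi_x\le0$.

\emph{Step 2: the case of bounded $r_j/\eps_j$.} Up to a dilation, $\Psi$ is the potential \eqref{eq:Airy} of an entire solution $u$ with $\eps=1$. By \eqref{eq:recession}, its blow-down is $\mathcal C$. By Lemma~\ref{lem:modica}, $\xi\le0$.

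Consider any ray. Along the adjacent bisectors, $\nabla\Psi$ converges exponentially to $(0,\pm m/2)$, so convexity gives $\Psi\ge m|y|/2-C$. Thus $\Psi(x+t,y)$ decreases, as $t\to\infty$, to a function $\Psi_\infty(y)\ge m|y|/2-C$. Its gradient lies in $P$, so $|\Psi_\infty'|\le m/2$. Therefore $\int\Psi_\infty''=m$.

On the other hand, $\Psi_\infty$ is the potential of a limit $\bar u$ of translates of $u$. From $0=\partial_{xx}\Psi_\infty=\bar u_x^2-\bar\xi$ we get $\bar u_x=\bar\xi=0$. So $\bar u$ is $\pm1$ or a single heteroclinic, and $m=1$.

All rays thus have multiplicity one. Since $u$ changes sign across each, their number is even. As the vertex is bad, all directions but one lie in an open half-plane. Their sum is a unit vector, by balancing. This contradicts Lemma~\ref{lem:odd}.

\emph{Step 3: the case $r_j/\eps_j\to\infty$.} Now $\tilde\mu=\Delta\Psi$ is a limit as in Proposition~\ref{prop:local}, on all of $\R^2$. It is not a translate $z+\mathcal C$. Otherwise, by Hausdorff convergence and \eqref{eq:neck}, the pair $(z_j+r_jz,r_j/3)$ would satisfy \eqref{eq:conical}, contrary to the choice of $r_j$. Hence at each vertex of $\tilde\mu$, the subdifferential of $\Psi$ is a convex polygon strictly contained in $P$. Its perimeter is smaller, so $\tilde\mu$ has no bad vertex.

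Take a ray of $\mathcal C$ whose adjacent sectors, above and below, have angles $\alpha$ and $\beta$ with $\alpha+\beta>\pi$. For large $t$, let $\sigma_t$ be the vertical segment at abscissa $t$ between the two adjacent bisectors. By \eqref{eq:bisector}, $\nabla\Psi=(0,\pm m/2)$ at its ends. So for almost every $t$, the edges crossing $\sigma_t$ have multiplicities $m_k$ and inclinations $\theta_k$ with
\[
 \sum_km_k\cos\theta_k=m .
\]
By \eqref{eq:recession}, $\tilde\mu\big(\bigcup_{t_0<t<2t_0}\sigma_t\big)=(m+o(1))t_0$ as $t_0\to\infty$. So we can choose $t$ with $\sum m_k<m+1$. All the edges crossing $\sigma_t$ are then horizontal, and $\Psi_x=0$ on them. Since $\Phi_P(-1,0)>0$, none of them extends to $x=-\infty$.

Number these edges $1,\dots,n$ from the top. At the left endpoint of edge $k$, let $\alpha_k$ and $\beta_k$ be the angles of the faces above and below it. No vertex is bad, so $\alpha_k+\beta_k\le\pi$. The faces are the regions where $\Psi$ is affine, and they are convex. The face between two consecutive parallel edges therefore gives $\beta_k+\alpha_{k+1}\ge\pi$.

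The top face has gradient $a=(0,m/2)$. For $z$ in this face and $w$ in the upper adjacent sector of $\mathcal C$,
\[
 \Psi(z+w)\le\Psi(z)+\Phi_P(w)=\Psi(z)+a\cdot w\le\Psi(z+w).
\]
So the face is stable under translation by this sector, and $\alpha_1\ge\alpha$. Likewise $\beta_n\ge\beta$. Adding these inequalities, we find
\[
 n\pi\ge\sum_k(\alpha_k+\beta_k)\ge\alpha+\beta+(n-1)\pi>n\pi .
\]
This contradiction completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:product}}\label{sec:product}
The potential is $W_{\rm sG}$. Since $\partial\Gamma=\p$, there is a unit section $\one$ over $\R^2\setminus\Gamma$ which equals $1$ near infinity and changes sign across each edge. We write $u\one$ for the fibre inner product, and $N_r$ for the open $r$-neighbourhood of $\Gamma$.

Call the midpoints of the edges \emph{pins}, and fix a small $\rho>0$. The \emph{gate} at a pin is the segment of length $2\rho$ centred there and perpendicular to the edge. Let the \emph{wall} $\Lambda$ be the union of $\partial N_\rho$ and the gates. We may assume $\Lambda\subset B_{R-2}$. The components of $\R^2\setminus\Lambda$ are called \emph{cells}. There is one cell $D_v$ for each vertex $v$, containing the half-edges at $v$. The other cells do not meet $N_\rho$.

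Near a pin we use coordinates in which the edge is the $x$-axis, the gate lies on the $y$-axis, and $\one=\sgn y$. Fix a smooth odd nondecreasing function $\beta$ equal to $1$ on $[1,\infty)$. On the $2\eps$-neighbourhood of $\Lambda$, define $g=\beta(y/\eps)$ along the gates and $g=\one$ elsewhere.

For $t\in[0,2]$, let $K_t(u)$ be the minimiser of \eqref{eq:K} under the constraint
\begin{equation}\label{eq:obstacle}
 |w-g|\le t+\eps^{-2}\dist(\cdot,\Lambda)^2\qquad\text{on that neighbourhood.}
\end{equation}
Truncation shows that $|w|\le1$, so the constraint is inactive near the edge of the neighbourhood. As before, $\Pi w=w$. Also $K_2=K$.

The squared distance is semiconcave. So the Laplacian of the upper obstacle is at most $C\eps^{-2}$, and that of the lower obstacle is at least $-C\eps^{-2}$. The Lewy--Stampacchia inequalities for two obstacles \cite{Tr} then give $|\eps^2\Delta w|\le C$. Hence $K_t$ is a compact homotopy. Its fixed points satisfy
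\begin{equation}\label{eq:forced}
 \eps^2\Delta u-W'(u)=f,\qquad |f|\le C,\qquad f\,(u-g)\ge0,
\end{equation}
where $f$ vanishes off the contact set.

Where $g=\one$ we have $f\one\le0$. If moreover $u\one\ge b$, then $\eps^2\Delta(1-u\one)\ge\kappa(1-u\one)$. Inside such a region $1-u\one$ is exponentially small, and so is the energy, by Caccioppoli's inequality.

Fix $\delta\ll\rho$. Let $A_t$ be the set of fixed points of $K_t$ such that
\begin{equation}\label{eq:At}
 u\one\ge b\ \text{ outside }N_\delta,\qquad \mu_u(D)\le\Hh(\Gamma\cap D)+\delta\ \text{ for every cell }D.
\end{equation}

\begin{claim}
Let $\delta$ be small, $\eps_j\to0$ and $u_j\in A_{t_j}$. Then $\mu_j\rightharpoonup\Hh|_\Gamma$, and $u_j\one\to1$ uniformly outside any neighbourhood of $\Gamma$.
\end{claim}

\begin{proof}
\emph{Step 1: the limit inside the cells.} Any limit $\mu$ is supported in $\overline{N_\delta}$. Off $\Lambda\cup\p$, Propositions~\ref{prop:local} and~\ref{prop:sG} apply. So in $D_v\setminus\p$, the measure $\mu$ is a sum of segments contained in $\overline{N_\delta}$. Each joins two different gates, or joins a gate to $v$ if $v$ is a puncture. For small $\delta$, two gates can be joined only if their half-edges are opposite.

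By the sign condition in \eqref{eq:At}, an odd number of these segments runs along each half-edge, counted with multiplicity. By the energy condition, this number is one.

Let $I$ be a maximal straight segment in $\Gamma$. The segments of $\mu$ which run along $I$ form the graph of a piecewise affine function $h$ on $I$. It can jump or bend at the gates. Elsewhere it can bend only at a puncture where $h=0$. It vanishes at both ends of $I$, because the last half-edges have no opposite.

\emph{Step 2: a barrier at the gates.} Consider a gate at $x=0$. Put $r=\rho/2$ and $Q=[-r,r]\times[-2\delta,2\delta]$, and let
\[
 \eta>\tfrac12\big(h^+(-r)+h^+(r)\big).
\]
We show that $u_j\to1$ uniformly near the part $\{y\ge\eta\}$ of the gate.

Choose a large disc $B_{R'}(z_0)$ whose upper boundary over $[-r,r]$ is the graph of a positive function $a$, with $a(\pm r)>h(\pm r)$ and $a(0)<\eta$. Slide the barriers $v^\lambda=v_{z_0+(0,\lambda),R'}$ of \eqref{eq:barrier} from $\lambda=3\delta$ down to $\lambda=0$. Initially $v^\lambda<-1$ on $Q$.

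On $\partial Q$ we always have $v^\lambda<u_j$. Indeed, $v^\lambda<-1$ at a fixed small distance below the graph of $a+\lambda$. On the rest of $\partial Q$, $1-u_j$ is exponentially small, while $v^\lambda\le1-c\eps_j^2$.

At a first interior contact point we would have $v^\lambda\ge-1$, and hence $y>\eps_j$. Near that point $f\le0$, because $g=1$ wherever it is defined. So $u_j$ would be a supersolution touched from below by a strict subsolution, which is impossible. Thus $u_j\ge v^0$ on $Q$, which proves the assertion. In particular,
\begin{equation}\label{eq:gate}
 h(0\pm)\le\tfrac12\big(h^+(-r)+h^+(r)\big).
\end{equation}

\emph{Step 3: $h=0$.} Suppose $h_0=\sup h>0$. By Step 1, $h_0$ is a one-sided limit of $h$ at some gate. At the leftmost such gate we have $h(-r)<h_0$ and $h(r)\le h_0$, which contradicts \eqref{eq:gate}. The same argument applies to $-h$, so $h=0$.

Step 2 now applies with any $\eta>0$, and also with the two sides exchanged. This gives the uniform convergence of $u_j\one$. It also shows that $\mu=\Hh|_\Gamma$ away from the pins and the punctures.

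\emph{Step 4: no atoms.} At the punctures, \eqref{eq:noatom} still holds. At a pin, test $\operatorname{div}T=-\eps^{-1}f\nabla u$ with $z\chi(|z|/r)$, where $r$ is now arbitrary and small. Almost everywhere on the contact set, $\nabla u=\nabla g\pm(2x/\eps^2,0)$ and $|x|\le2\eps$. So $|z\cdot\nabla u|\le C$ there, and the term containing $f$ is $O(r)$.

The energy in $B_r$ within $3\eps$ of the gate is also $O(r)$, since $|\nabla u|\le C/\eps$ by \eqref{eq:forced}. Elsewhere \eqref{eq:grad} holds. We obtain $\mu_j(B_r)\le C\mu_j(B_{2r}\setminus B_r)+Cr$, so $\mu$ has no atom at the pin.
\end{proof}

By the Claim, for small $\eps$ the inequalities \eqref{eq:At} hold with a uniform margin on all the sets $A_t$. These sets therefore form an open and closed family, and $\ind A_0=\ind A_2$. By the Claim and Proposition~\ref{prop:global}, $A_2$ is the set which defines $\deg\Gamma$.

The image of $K_0$ lies in the affine space of sections equal to $g$ on $\Lambda$. This space is a product over the cells, $K_0$ acts on each factor separately, and $A_0$ is a product $\prod_DA(D)$. If no factor is empty, each is open and closed in the corresponding fixed point set, and
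\[
 \deg\Gamma=\prod_D\ind A(D).
\]
If some factor is empty, then $\deg\Gamma=0$.

In a cell which does not meet $\Gamma$, the map $K_0$ sends the convex set $\{u\one\ge b\}$ into $\{u\one\ge G(b)\}$, and $G(b)>b$. Its only fixed point in this set is $\one$, by the maximum principle. Such a cell contributes the factor $1$.

Let $S_v$ be the star obtained by extending each half-edge at $v$ by a unit length beyond its pin. The argument above works for pins at any interior points of the edges. Apply it to $S_v$, with the same pins and the same small $\rho$ and $\delta$. The central cell is $D_v$, and it carries the same fixed point problem as before. The $n_v$ cells at the free ends are all congruent.

Each end cell is also congruent to the two cells meeting a segment of length two pinned at its midpoint. That segment has degree $1$, as observed in Step 1 of Proposition~\ref{prop:star} without using the product formula. So the factor of an end cell is nonempty, and its index $\iota$ satisfies $\iota^2=1$.

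If some $A(D_v)$ is empty, then $\deg\Gamma=\deg S_v=0$ and we are done. Otherwise $\deg S_v=\iota^{n_v}\ind A(D_v)$ for every $v$. Since $\sum_vn_v$ is even,
\[
 \prod_v\deg S_v=\prod_v\ind A(D_v)=\deg\Gamma .
\]
This proves Proposition~\ref{prop:product}.\qed

\begin{thebibliography}{KLPW}

\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976), 83--97.

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[BPG]{BPG} M. Badran, M. del Pino and M. A. M. Guaraco, \emph{A two-dimensional Allen--Cahn theory for interfaces with boundary}, arXiv:2607.29588.

\bibitem[CM]{CM} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES \textbf{137} (2023), 245--342.

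\bibitem[FS]{FS} J. Fr\"ohlich and M. Struwe, \emph{Variational problems on vector bundles}, Comm. Math. Phys. \textbf{131} (1990), 431--464.

\bibitem[GD]{GD} A. Granas and J. Dugundji, \emph{Fixed point theory}, Springer, 2003.

\bibitem[GL]{GL} M. A. M. Guaraco and S. Lynch, \emph{Plateau's problem via the Allen--Cahn functional}, arXiv:2305.00363.

\bibitem[HT]{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 49--84.

\bibitem[KLPW]{KLPW} M. Kowalczyk, Y. Liu, F. Pacard and J. Wei, \emph{End-to-end construction for the Allen--Cahn equation in the plane}, Calc. Var. Partial Differential Equations \textbf{52} (2015), 281--302.

\bibitem[LW]{LW} Y. Liu and J. Wei, \emph{Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane}, Rev. Mat. Iberoam. \textbf{38} (2022), 355--432.

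\bibitem[Mo]{Mo} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.

\bibitem[PR]{PR} F. Pacard and M. Ritor\'e, \emph{From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. \textbf{64} (2003), 359--423.

\bibitem[Sm]{Sm} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{145} (2015), 1313--1330.

\bibitem[Tr]{Tr} G. M. Troianiello, \emph{Elliptic differential equations and obstacle problems}, Plenum Press, 1987.

\bibitem[Wa]{Wa} K. Wang, \emph{Some remarks on the structure of finite Morse index solutions to the Allen--Cahn equation in $\R^2$}, arXiv:1506.00499.

\end{thebibliography}

\end{document}
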